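# The geography of surfaces with prescribed fundamental group, up to a square root

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be the fundamental group of a smooth complex projective variety. We prove that every pair of positive integers $(\chi,K^2)$ with
$$4\chi+C\sqrt\chi\le K^2\le 9\chi-C\sqrt\chi,\qquad C=C(G),$$
is realized by a smooth projective surface with ample canonical class and fundamental group $G$. With the upper error term replaced by $C_\varepsilon\chi^{1/2+\varepsilon}$, the surface can be chosen hyperbolic. This proves two conjectures of Troncoso and Urzúa. The lower boundary is optimal, including the order of its error term.

## 1. Introduction

We work over $\mathbb C$. For a smooth projective surface $S$ write $\chi=\chi(\mathcal O_S)$ and $e=c_2$, and let
$$\sigma=K^2-8\chi=\tfrac13(K^2-2e)$$
be the signature. The *Chern slope* is $c_1^2/c_2=K^2/(12\chi-K^2)$. The lines $K^2=4\chi,\ 8\chi,\ 9\chi$ have Chern slopes $\frac12,\ 2,\ 3$. A compact complex manifold is *hyperbolic* if every holomorphic map from $\mathbb C$ to it is constant. A *projective group* is the fundamental group of a smooth projective variety.

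### Previous results

The main theorem of Urzúa [U2] produces surfaces of general type with Chern slope in $(2,3)$, together with a fibration over a given curve that induces an isomorphism on $\pi_1$. The best later results that we know are the following.

* Roulleau and Urzúa [RU] proved that the Chern slopes of minimal surfaces of general type with the fundamental group of a given curve, including the trivial group, are dense in $[1,3]$.
* Troncoso and Urzúa [TU] extended this to every projective group. They conjectured that density in $[1,3]$ also holds (i) for surfaces with ample canonical class, and (ii) for hyperbolic surfaces, when the group is that of a hyperbolic surface.
* Falla Luza [Fa] proved, for every projective group, density in $[\frac12,3]$, and density in $[\frac12,2]$ with ample canonical class. He leaves (i) open on $[2,3]$.

These are density statements about slopes. For individual pairs $(\chi,K^2)$, Persson [Pe, Theorem 3] realized all pairs of positive integers with
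$$2\chi-6\le K^2\le 8\chi-c\chi^{2/3}\qquad (c\text{ an absolute constant})$$
by simply connected minimal surfaces of general type. Chen [Ch] filled a further region, which includes pairs of positive signature. Its slopes do not exceed the value $71/26$ approached in [U1]; see the introduction of [RU].

### New results

**Theorem A.** *Let $Y$ be a smooth connected projective variety. There are a constant $C=C(Y)$ and, for each $\varepsilon>0$, a constant $C_\varepsilon=C(Y,\varepsilon)$ with the following properties. Let $x,y$ be positive integers with*
$$4x+C\sqrt x\ \le\ y\ \le\ 9x-C\sqrt x .$$

1. *There are a smooth projective surface $S$ with $K_S$ ample, $\chi(\mathcal O_S)=x$ and $K_S^2=y$, and a morphism $S\to Y$ inducing an isomorphism $\pi_1(S)\cong\pi_1(Y)$.*
2. *If moreover $y\le 9x-C_\varepsilon x^{1/2+\varepsilon}$, then $S$ can be chosen hyperbolic.*

*If $Y$ is a curve, the morphism $S\to Y$ is surjective with connected fibres.*

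**Theorem B.** *Let $G$ be the product of two copies of the fundamental group of a genus $2$ curve. Every minimal surface of general type with fundamental group $G$ satisfies $K^2\ge 4\chi+\sqrt{\chi/2}$.*

Thus, in a statement valid for all groups, the lower boundary in Theorem A is optimal up to the value of $C$. The coefficient $9$ is optimal by the Bogomolov–Miyaoka–Yau inequality. We do not claim that the upper error terms are optimal. Indeed, Rito and Roulleau [RR] conjecture that a certain infinite sequence of surfaces with $K^2=9\chi-18$ is simply connected.

**Corollary C.**

1. *For every projective group $G$, every rational number in $(\frac12,3)$ is the Chern slope of a hyperbolic surface with ample canonical class and fundamental group $G$. In particular both conjectures of [TU] hold, the second with no hypothesis on the projective group.*
2. *There is an absolute constant $C_0$ such that every pair of positive integers with $2\chi-6\le K^2\le 9\chi-C_0\sqrt\chi$ is realized by a simply connected minimal surface of general type.*

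*Proof.* For a rational slope $r$, apply Theorem A(2) with $\varepsilon<\frac12$ to a distant lattice point on the ray $y=\frac{12r}{1+r}x$. For (2), take $Y$ to be a point. A large $C_0$ forces $\chi$ to be large, and then Persson's region and that of Theorem A cover the stated range. ∎

### Method and credits

We use Hirzebruch's arrangement of four elliptic curves [Hi]; see [BHH] for the ball quotients obtained from such arrangements. We pull it back by isogenies of arbitrary degree and descend it to Kummer surfaces. The surface $S$ is an abelian cover of fixed degree $36$, branched along a pull-back of this arrangement and four auxiliary curves.

Descending Hirzebruch's arrangement to a simply connected surface and adding general branch curves is an idea of [RU]. Prescribing $\pi_1$ by a complete intersection in a product comes from [Ca2, TU]. Adjusting invariants by singular points of the branch curve is Persson's method [Pe]. Lemma 4 below is an argument in the style of Zariski and Nori [No].

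## 2. Isogenies with prescribed invariants

Call a pair of integers $(N,s)$ **admissible** if
$$N\ge1,\qquad s\equiv3 \pmod 6,\qquad s\ge5\sqrt N .$$
For such a pair consider the system, in integers $h_1,\dots,h_4$,
$$\sum h_i=s,\qquad s^2-3\sum h_i^2=6N. \tag{1}$$
Its solvability is a form of Cauchy's lemma on polygonal numbers.

**Lemma 1.** *For admissible $(N,s)$ the system (1) has a solution. For each $0<\eta<1$ there is a constant $c_\eta$, independent of $(N,s)$, such that some solution satisfies $\gcd(h_i,N)\le c_\eta s^\eta$ for all $i$.*

*Proof.* Put $n=s^2/3-8N$. Then $n\equiv3\pmod 8$ and $n\ge s^2/75$. By Gauss, $n=X_1^2+X_2^2+X_3^2$ is solvable, and all $X_i$ are odd. Changing the sign of $X_3$ shows that exactly half of the representations satisfy $s+X_1+X_2+X_3\equiv0\pmod 4$. These give distinct solutions of (1):
$$4(h_1,h_2,h_3,h_4)=s(1,1,1,1)+X_1(1,1,-1,-1)+X_2(1,-1,1,-1)+X_3(1,-1,-1,1).$$

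By Gauss's class number formula for three squares and Siegel's theorem [Si], an integer $n\equiv 3 \pmod 8$ has $\gg_\delta n^{1/2-\delta}$ representations, for every $\delta>0$. So (1) has $\gg_\eta s^{1-\eta/4}$ solutions.

We now count the solutions with $\gcd(h_1,N)>s^\eta$. Let $\tau$ be the divisor function. Since $|h_1|\le s$, there are at most $\tau(N)(2s^{1-\eta}+1)$ possible values of $h_1$. Once $h_1$ is fixed, the solution is determined by $a=h_2-h_3$ and $b=h_3-h_4$. Moreover
$$2(a^2+ab+b^2)=3(h_2^2+h_3^2+h_4^2)-(h_2+h_3+h_4)^2$$
is then a fixed number, at most $s^2$. The equation $a^2+ab+b^2=m$ has at most $6\tau(m)$ solutions if $m\geq1$, and one if $m=0$. The bound $\tau(m)\ll_\delta m^\delta$ therefore gives $\ll_\eta s^{1-\eta/2}$ solutions in all.

The same count applies to $h_2,h_3,h_4$. So for large $s$ some solution has all $\gcd(h_i,N)\le s^\eta$. The finitely many remaining pairs are absorbed in $c_\eta$. ∎

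Let $\zeta=e^{\pi i/3}$, $T=\mathbb C/\mathbb Z[\zeta]$ and $J=T\times T$. The row vectors
$$\ell_1=(1,0),\quad \ell_2=(0,1),\quad \ell_3=(1,1),\quad \ell_4=(1,\zeta)$$
define homomorphisms $J\to T$, whose kernels form Hirzebruch's arrangement. For $i\ne j$ the determinant of $(\ell_i,\ell_j)$ is a unit, so $(\ell_i,\ell_j):J\to T\times T$ is an isomorphism.

**Lemma 2.** *Let $(N,s)$ be admissible and let $(h_i)$ solve (1). There are a principally polarized abelian surface $(A,\Theta)$ and an isogeny $\phi:A\to J$ of degree $N$ such that $F_i=\ker(\ell_i\phi)$ satisfies $\Theta\cdot F_i=h_i$. The number $c_i$ of components of $F_i$ divides $\gcd(h_i,N)$.*

*Proof.* Put $p=h_3-h_1-h_2$ and $q=h_4-h_1-h_2$. Then $p+q\equiv s\equiv0\pmod 3$, so
$$\xi=\frac{2p-q}3+\frac{2q-p}3\,\zeta\in\mathbb Z[\zeta].$$
The Hermitian matrix $M=\begin{pmatrix}h_1&\xi\\ \bar\xi&h_2\end{pmatrix}$ satisfies $\ell_iM\ell_i^*=h_i$ for all four $i$, where $*$ denotes conjugate transpose. Since $|\xi|^2=(p^2-pq+q^2)/3$, we have
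$$3\det M=\sum_{i<j}h_ih_j-\sum h_i^2=3N .$$
As $\det M>0$ and $\sum h_i>0$, the matrix $M$ is positive definite.

Identify $J$ with its dual by the product polarization. Then $\mathrm{NS}(J)$ is the group of Hermitian $2\times2$ matrices over $\mathbb Z[\zeta]$, and the ample classes are the positive definite ones [BL, §5.2]. Self-intersection is $2\det$, so
$$M\cdot M'=\det M\,\operatorname{tr}(M^{-1}M').$$
The kernel of a nonzero row vector $\ell:J\to T$ has class $\ell^*\ell$.

Every polarization is the pull-back of a principal one by an isogeny [BL, Proposition 4.1.2]. So there are $(A,\Theta)$ and an isogeny $\psi:J\to A$ with $\psi^*\Theta=M$, and $\deg\psi=N$. Let $\phi=\hat\psi\circ\lambda_\Theta:A\to J$, where $\lambda_\Theta:A\to\hat A$ is the polarization. Then $\deg\phi=N$ and $\phi\psi=M$. Hence $\psi^*F_i=\ker(\ell_iM)$, and
$$N\,(\Theta\cdot F_i)=\psi^*\Theta\cdot\psi^*F_i=N\operatorname{tr}(\ell_i^*\ell_iM)=Nh_i .$$
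Finally, the components of $F_i$ are translates of one another. So $c_i$ divides both $\Theta\cdot F_i=h_i$ and $F_j\cdot F_i=N$, where $j\ne i$. ∎

## 3. The base surfaces

Fix $Y$ from now on.

**Proposition 3.** *There are constants $d,\lambda>0$ and $\kappa\ge0$, depending only on $Y$, with the following property. For every admissible $(N,s)$ and every solution of (1), there are a smooth projective hyperbolic surface $W$, a very ample divisor $H$ on $W$, and smooth, possibly disconnected, curves $D_1,\dots,D_4\subset W$ such that, with $D=\sum D_i$:*

* **(a)** *There is a morphism $W\to Y$ inducing an isomorphism on $\pi_1$. If $Y$ is a curve, it is surjective with connected fibres.*
* **(b)** *The numbers $K_W^2$, $\sigma(W)$, $K_W\cdot H$ and $H^2$ depend only on $Y$.*
* **(c)** *Each $D_i$ is divisible by $3$ in $\operatorname{Pic}W$, and $D_i^2=0$. The curve $D$ has at most $18\sum\gcd(h_i,N)$ irreducible components.*
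* **(d)** *There is a set $Q$ of $648\,dN$ points such that, for all $i\neq j$, the curves $D_i$ and $D_j$ meet transversally and $D_i\cap D_j=Q$.*
* **(e)** *$H\cdot D=\lambda s$ and $K_W\cdot D=\kappa s$.*

*Proof.* **Step 1: an arrangement on a Kummer surface.** Take $A,\Theta,\phi$ from Lemma 2. The kernels of the $\ell_i$ contain $1+4\cdot3=13$ of the $16$ points of $J[2]$. Choose $z_0\in J[2]$ outside them, and put
$$D_i'=\{z\in A:\ 6\,\ell_i\phi(z)=\ell_i(z_0)\}.$$
This smooth curve is invariant under $-1$, is disjoint from $A[2]$, and is numerically equivalent to $36F_i$. Any two of the $D_i'$ meet transversally, exactly in the $6^4N$ points of $(6\phi)^{-1}(z_0)$.

Let $\tilde A$ be the blow-up of $A$ at $A[2]$, with exceptional curves $e_1,\dots,e_{16}$. Let $\varpi:\tilde A\to Z=\tilde A/\pm1$ be the map to the Kummer K3 surface, and put $\bar D_i=\varpi(D_i')$. The $\bar D_i$ are smooth, and any two meet transversally in the same set $\bar Q$ of $648N$ points.

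Let $T_i$ be the quotient of $A$ by the identity component of $F_i$. Then $D_i'$ consists of $36c_i$ fibres of $A\to T_i$, none lying over $T_i[2]$. So $\bar D_i$ consists of $18c_i$ smooth fibres of $Z\to T_i/\pm1=\mathbb P^1$. In particular $\bar D_i^2=0$, and $\bar D_i$ is divisible by $3$ in $\operatorname{Pic}Z$.

**Step 2: a polarization of fixed degree.** Since $3\Theta$ is very ample, each $3\Theta-e_k$ is base point free on $\tilde A$. By Nakai's criterion,
$$L=49\Theta-\sum e_k=\Theta+\sum(3\Theta-e_k)$$
is ample. Since $\varpi^*\varpi_*L\equiv2L$, the class $\varpi_*L$ is ample. On a K3 surface three times an ample class is very ample [SD], so $H_Z=3\varpi_*L$ is very ample. Its square is an absolute constant, and
$$H_Z\cdot\sum\bar D_i=3\cdot49\cdot36\,s .$$

**Step 3: a complete intersection.** Fix a smooth hyperbolic surface $Y_0\subset\mathbb P^3$ [BG]. It is simply connected. Put $Y'=Y\times Y_0$ and $m=\dim Y'$, and fix a very ample divisor $H'$ on $Y'$. On $Y'\times Z$ let $H=2(H'+H_Z)$. Let $W$ be the intersection of $m$ general members of $|H|$, and write $H$ also for the restriction to $W$. Let $D_i$ and $Q$ be the preimages of $\bar D_i$ and $\bar Q$ in $W$.

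The Lefschetz theorem gives $\pi_1(W)\cong\pi_1(Y'\times Z)=\pi_1(Y)$. If $Y$ is a curve, the fibres of $W\to Y$ are intersections of three very ample divisors in the fourfold $Y_0\times Z$, so they are nonempty and connected. This proves (a). Statement (b) follows from adjunction, because $K_Z=0$, $c_2(Z)=24$ and $H_Z^2$ is fixed.

By Bertini, the preimage of each component of $\bar D_i$ is a smooth connected curve. Also $W$ meets $Y'\times\{z\}$ transversally in $d=(2H')^m$ points for each $z\in\bar Q$, so $W\to Z$ is étale there. This gives (c) and (d).

The numbers $H\cdot D$ and $K_W\cdot D$ are obtained by intersecting $Y'\times\sum\bar D_i$ with $H^{m+1}$ and $(K_{Y'}+mH)H^m$. Only the terms linear in $H_Z$ contribute. This gives (e), with $\lambda>0$.

Next we show that $W\to Y_0$ is finite. Since $H$ is twice a very ample class, containing a given positive-dimensional subvariety imposes at least three conditions on $|H|$. As $\dim Y_0=2$, each successive general hypersurface contains no positive-dimensional component of any fibre, over $Y_0$, of the preceding intersection. So the maximal fibre dimension drops from $m$ to $0$.

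Being finite over $Y_0$, the surface $W$ is hyperbolic. It has no rational curves, so $K_W$ is nef and $\kappa\ge0$. ∎

## 4. The covers

### 4.1 Construction

Let $\Gamma=(\mathbb Z/3)^2\oplus(\mathbb Z/2)^2$. Let $a,a'$ be a basis of the first summand and $b_3,b_4$ a basis of the second. There are two variants:
$$\text{variant I: }\ b_1=-a,\ \ b_2=-a';\qquad\qquad \text{variant II: }\ b_1=a+a',\ \ b_2=a-a'.$$
In both, $\Gamma=\bigoplus_{j=1}^4\langle b_j\rangle$.

Take $W,H,D$ from Proposition 3, and integers $t\ge u\ge1$. Put $t_1=t_2=t_4=u$ and $t_3=t$. We shall choose curves $B_j\in|6t_jH|$ with prescribed multiplicities $m_j(P)$ at the points of a finite set $\Sigma\subset W\setminus Q$. This set consists of:

* $r_k\geq 0$ points of *type $k$* outside $D$, for $k=1,\dots,6$;
* in variant II only, one point on each irreducible component of $D$. It has *type IIa* if it lies on $D_1+D_2$, and *type IIb* if it lies on $D_3+D_4$.

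The multiplicities are in the following table. Its last two rows and last four columns are explained below.

| type | lies on | $(m_1,m_2,m_3,m_4)$ | label of $E_P$ | $n_P$ | $\mu_P$ | $v_P$ |
|---|---|---|---|---|---|---|
| 1 | | $(0,0,6,0)$ | $0$ | 1 | 3 | $(-144,288)$ |
| 2 | | $(0,0,8,0)$ | $0$ | 1 | 4 | $(-324,540)$ |
| 3 | | $(0,0,3,3)$ | $b_3+b_4$ | 2 | 3 | $(-81,135)$ |
| 4 | | $(0,0,5,1)$ | $b_3+b_4$ | 2 | 3 | $(-81,207)$ |
| 5 | | $(4,1,0,0)$ | $b_1+b_2$ | 3 | 10/3 | $(-100,156)$ |
| 6 | | $(4,2,0,0)$ | $b_1-b_2$ | 3 | 4 | $(-196,188)$ |
| IIa | $D_1+D_2$ | $(4,1,0,0)$ | $0$ | 1 | 4 | $(-324,156)$ |
| IIb | $D_3+D_4$ | $(1,2,0,0)$ | $0$ | 1 | 8/3 | $(-100,28)$ |
| $Q$ | all $D_i$ | $(0,0,0,0)$ | $-a-a'$ | 3 | 8/3 | $(-36,52/3)$ |
| I | one $D_i$ | $(1,0,0,0)$ or $(0,1,0,0)$ | $0$ | 1 | 4/3 | $(-4,-44/3)$ |

Let $W_1$ be the blow-up of $W$ at $Q\cup\Sigma$, with exceptional curves $E_P$, and put
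$$L_j=6t_jH-\sum_{P\in\Sigma}m_j(P)E_P .$$
Throughout this section we assume that
$$|L_j-H|\ \text{ is base point free for } j=1,\dots,4. \tag{2}$$
Then $|L_j|$ is base point free and $L_j^2>0$. Choose general members of the four systems $|L_j|$. By Bertini they are smooth and irreducible. Together with the $E_P$ and the strict transform of $D$, they form a simple normal crossing divisor. Let $B_j$ be their images in $W$, and put $B=\sum B_j$. All singularities of $D+B$ are ordinary multiple points.

In variant II put $\tilde W=W_1$. In variant I let $\tilde W$ be the further blow-up at the nodes
$$B_1\cap(D_1+D_2)\qquad\text{and}\qquad B_2\cap(D_3+D_4).$$
These are the points of *type I*. There are $6u\lambda s$ of them, and every component of $D$ contains one, because $H$ is ample.

Let $\Delta=\sum\Delta_k\subset\tilde W$ be the reduced total transform of $D+B$, written as a sum of irreducible curves. Put
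$$U=\tilde W\setminus\Delta=W\setminus(D+B).$$

The curves $D_i,B_1,B_2$ are divisible by $3$ in $\operatorname{Pic}W$, and $B_3,B_4$ are divisible by $2$. Combining the monodromies of the corresponding cyclic covers gives a surjection $\rho:\pi_1(U)\to\Gamma$ with the following values on meridians:
$$D_1,D_2\mapsto a,\qquad D_3,D_4\mapsto a',\qquad B_j\mapsto b_j .$$
Let $\gamma_k$ be a meridian of $\Delta_k$. We call $\rho(\gamma_k)$ the *label* of $\Delta_k$, and denote its order by $n_k$. At an ordinary multiple point $P$ we have the standard relation
$$\text{a meridian of }E_P\text{ is a product of meridians, one for each branch through }P. \tag{3}$$
This gives the labels of the $E_P$ and their orders $n_P$ in the table.

Let $f:S\to\tilde W$ be the normal projective $\Gamma$-cover defined by $\rho$. At every node of $\Delta$, the two labels generate subgroups with trivial intersection. For nodes on an exceptional curve this is read from the table. For the other nodes it follows from the choice of the $b_j$, since the only exceptions were the points of type I, which have been blown up. Hence $f$ has the local form
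$$(z_1,z_2)\mapsto(z_1^{n_k},z_2^{n_l})$$
over $\Delta_k\cap\Delta_l$, and $S$ is smooth and connected.

### 4.2 The fundamental group

**Lemma 4.** *Let $\Delta'$ be a simple normal crossing divisor on a smooth projective surface $X$. Let $R$ be a component of $\Delta'$ such that $|R|$ is base point free and $R^2>0$. Then a meridian of $R$ is central in $\pi_1(X\setminus\Delta')$.*

*Proof.* Choose a tubular neighbourhood $V\to R$ that meets the other components of $\Delta'$ in fibres. Then $V\setminus\Delta'$ is an oriented punctured-disc bundle, so the meridian is central in $\pi_1(V\setminus\Delta')$.

The morphism defined by $|R|$ has two-dimensional image. By the Zariski–Lefschetz theorem [FL, Theorem 1.1], the map $\pi_1(R'\setminus\Delta')\to\pi_1(X\setminus\Delta')$ is surjective for all $R'$ in a dense Zariski open subset of $|R|$. Such an $R'$ can be taken so close to $R$ that $R'\subset V$. Hence $\pi_1(V\setminus\Delta')\to\pi_1(X\setminus\Delta')$ is surjective. ∎

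**Proposition 5.** *The morphism $S\to W$ induces an isomorphism on $\pi_1$, and hence so does $S\to Y$. If $Y$ is a curve, $S\to Y$ is surjective with connected fibres.*

*Proof.* Let $\Pi$ be the quotient of $\pi_1(U)$ by the normal closure of all $\gamma_k^{n_k}$. We have $\pi_1(f^{-1}U)=\ker\rho$, and the meridians of $f^{-1}(\Delta)$ are the conjugates in $\pi_1(U)$ of the $\gamma_k^{n_k}$. Therefore
$$\pi_1(S)=\ker(\Pi\to\Gamma).$$

By Lemma 4, applied on $W_1$, the meridian $\beta_j$ of $B_j$ is central in $\pi_1(U)$. In $\Pi$ we have $\beta_1^3=\beta_2^3=\beta_3^2=\beta_4^2=1$. So the central subgroup $\Pi_0=\langle\beta_1,\dots,\beta_4\rangle$ has order at most $36$. It surjects onto $\Gamma$, so it maps isomorphically onto $\Gamma$. Hence $\pi_1(S)\to\Pi/\Pi_0$ is an isomorphism.

Every component of $D$ contains a point $P$ of type I, IIa or IIb. Exactly one branch at $P$ belongs to $D$, and the others belong to $B$. Since $n_P=1$, the meridian of $E_P$ is trivial in $\Pi$. By (3), the meridians of this component of $D$ are trivial in $\Pi/\Pi_0$.

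So the kernel of $\pi_1(U)\to\Pi/\Pi_0$ contains all meridians of $D+B$. These normally generate the kernel of the surjection $\pi_1(U)\to\pi_1(W)$. Conversely, all $\gamma_k$ are trivial in $\pi_1(\tilde W)=\pi_1(W)$. Thus $\Pi/\Pi_0=\pi_1(W)$.

If $Y$ is a curve, a general fibre $F$ of $W\to Y$ is smooth and connected. It is transversal to $D+B$ and meets every $B_j$. So $\pi_1(F\cap U)\to\Gamma$ is surjective, and the preimage of $F$ in $S$ is connected. By Stein factorization, all fibres are connected. ∎

### 4.3 Ampleness and hyperbolicity

For a blown-up point $P$ put
$$\mu_P=\sum\Big(1-\frac1n\Big)m,\qquad \nu_P=\sum\Big(1-\frac1{n^2}\Big)m^2 .$$
The sums run over the irreducible components of $D+B$, where $m$ is the multiplicity of the component at $P$ and $n$ is the order of its label.

**Proposition 6.** *In variant II the surface $S$ is hyperbolic. In both variants, $K_S$ is ample if $K_S^2>0$.*

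*Proof.* Since $W$ is hyperbolic, a nonconstant holomorphic map $\mathbb C\to S$ has image in a component $E'$ of some $f^{-1}(E_P)$. The local form of $f$ shows that these components are smooth and disjoint. By Riemann–Hurwitz,
$$2g(E')-2=\deg(E'\to E_P)\,(\mu_P-2).$$
The table gives $\mu_P>2$, and so $g(E')\ge2$, unless $P$ has type I. This proves the first assertion.

If $P$ has type I, then $f^*E_P$ is reduced and consists of $12$ disjoint rational curves, permuted transitively by $\Gamma$. Since $(f^*E_P)^2=-36$, each is a $(-3)$-curve.

So in both variants $S$ has only finitely many rational curves, and none is a $(-1)$-curve or a $(-2)$-curve. Thus $K_S$ is nef. If $K_S^2>0$, then $S$ is minimal of general type without $(-2)$-curves, so $K_S$ is ample. ∎

### 4.4 The invariants

Put $\omega_k=1-1/n_k$. The ramification formula and additivity of the Euler number give
$$K_S\equiv f^*\Big(K_{\tilde W}+\sum\omega_k\Delta_k\Big),\qquad
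\frac{e(S)}{36}=e(\tilde W)-\sum\omega_k\,e(\Delta_k)+\sum_{k<l}\omega_k\omega_l\,\Delta_k\cdot\Delta_l .$$
By adjunction and $3\sigma=K^2-2e$, these imply
$$\sigma(S)=36\,\sigma(\tilde W)-12\sum(1-n_k^{-2})\,\Delta_k^2 .$$
Expressing both invariants on $W$, and using $D_i^2=0$, we get
$$(K_S^2,\sigma(S))=\Big(36\big(K_W+\tfrac23D+(11u+3t)H\big)^2,\ \ 36\sigma(W)-(1092u^2+324t^2)H^2\Big)+\sum_Pv_P ,$$
where $P$ runs over all blown-up points and
$$v_P=\Big(-36\big(\mu_P-2+n_P^{-1}\big)^2,\ \ 12\big(\nu_P-2-n_P^{-2}\big)\Big).$$
These vectors form the last column of the table. We write $v_1,\dots,v_6$ for those of types $1,\dots,6$.

Since $D^2=12|Q|$, the term $16D^2$ and the points of $Q$ together contribute
$$|Q|\,(192-36,\ 52/3)=(9\alpha N,\ \alpha N),\qquad \alpha:=11232\,d .$$
This vector lies on the Bogomolov–Miyaoka–Yau line $K^2=9\sigma$.

Set $\theta=1$ in variant I and $\theta=0$ in variant II. Define $\Phi=(\Phi_1,\Phi_2)$ by
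$$\begin{aligned}
\Phi_1&=9\alpha N+\big(48\kappa+48(11u+3t)\lambda-24\theta u\lambda\big)s+36\big(K_W+(11u+3t)H\big)^2,\\
\Phi_2&=\alpha N-88\theta u\lambda s+36\sigma(W)-(1092u^2+324t^2)H^2 .
\end{aligned}\tag{4}$$
In each variant these are polynomials in $(N,s,u,t)$ whose coefficients depend only on $Y$. We have shown that
$$(K_S^2,\sigma(S))=\Phi(N,s,u,t)+\sum_{P\text{ of type IIa, IIb}}v_P+\sum_{k=1}^6r_kv_k. \tag{5}$$

## 5. Filling the gaps

The pairs $(K^2,\sigma)$ lie in the lattice
$$\Lambda=\{(p_1,p_2)\in\mathbb Z^2:\ p_1\equiv p_2 \bmod 8\}.$$
The coordinates $(\chi,K^2)$ identify $\Lambda$ with $\mathbb Z^2$. In these coordinates $-v_1,\dots,-v_6$ are
$$(54,144),\quad(108,324),\quad(27,81),\quad(36,81),\quad(32,100),\quad(48,196).$$
The pairs $(v_3,v_4)$ and $(v_5,v_6)$ have determinants $-729$ and $1472$, which are coprime. So $v_3,\dots,v_6$ generate $\Lambda$. The vectors $v_1,v_2$ generate a sublattice of index $I=1944$.

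Below, $\|\cdot\|$ is the maximum norm in the coordinates $(K^2,\sigma)$.

**Proposition 7.** *For every $R>0$ there are a vector $w\in\Lambda$ and an integer $u_0$, depending only on $R$ and $Y$, with the following property. Let $(N,s)$ be admissible and let $t\ge u\ge u_0$. Choose a variant. In variant II, assume that (1) has a solution with*
$$72\gcd(h_i,N)\le u\quad\text{for all } i. \tag{6}$$
*Then every $p\in\Lambda$ with*
$$\|p-\Phi(N,s,u,t)-tw\|\le Rt$$
*equals $(K_S^2,\sigma(S))$ for a surface $S$ of that variant.*

*Proof.* Every $z\in\Lambda$ with $\|z\|\le(R+324)t$ can be written as
$$z=r_1'v_1+r_2'v_2+\sum_{k=3}^6r_kv_k,\qquad 0\le r_3,\dots,r_6<I,\quad |r_1'|,|r_2'|\le R't,$$
with integer coefficients, where $R'$ is an integer depending only on $R$. Put $w=R'(v_1+v_2)$.

Construct $W$ from a solution of (1), satisfying (6) in variant II. By Proposition 3(c), there are at most $u$ points of types IIa and IIb.

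*Claim.* If $u_0$ is large, then for all $0\le r_1,r_2\le2R't$ and $0\le r_3,\dots,r_6<I$ the set $\Sigma$ can be chosen so that (2) holds.

Each class $H-E_P$ is base point free, and so is any sum of base point free classes. For $j=1,2,4$ we have
$$\sum_Pm_j(P)\le4u+20I\le6u-1$$
when $u_0$ is large. So (2) holds for these $j$, wherever the points lie.

For $j=3$ we place the points of types 1 and 2 specially. Given $r\geq 0$, put $k=\lfloor\sqrt{r/H^2}\rfloor$. Take the $k^2H^2$ intersection points of two general members of $|kH|$ (none if $k=0$), and add $r-k^2H^2\le(2k+1)H^2$ general points. These $r$ points avoid $D$ and all points chosen earlier. The pencil spanned by the two curves becomes base point free on the blow-up. Hence, summing over these $r$ points, $cH-\sum E_P$ is base point free for some integer $c\le3H^2(\sqrt r+1)$.

Do this for $r=r_1$ and for $r=r_2$. Then (2) holds for $j=3$ as soon as
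$$6t-1\ \ge\ 20I+(6+8)\cdot3H^2\big(\sqrt{2R't}+1\big).$$
This is true for all $t\ge u_0$ if $u_0$ is large, and the claim follows.

Let $p_0\in\Lambda$ be the invariants of the surface with all $r_k=0$. By (5), $\|p_0-\Phi\|\le324u\le324t$. Decompose $z=p-p_0-tw$ as above, and put $r_i=r_i'+R't$ for $i=1,2$. Then $p=p_0+\sum_{k=1}^6 r_kv_k$, and the claim and (5) finish the proof. ∎

## 6. Proof of Theorem A

Apply Proposition 7 with
$$R=973H^2+9\alpha+6(48\kappa+1440\lambda).$$
This gives $w=(w_1,w_2)$ and $u_0$, depending only on $Y$. Enlarge $u_0$ so that $u_0\ge\max(72,|w_2|)$. Put
$$\Psi=(\Psi_1,\Psi_2)=\Phi+tw .$$
Unless indicated otherwise, implied constants depend only on $Y$. In particular they do not depend on $C$ or $C_\varepsilon$.

Given $(x,y)$, put $\sigma=y-8x$. Then $(y,\sigma)\in\Lambda$, and
$$y+\sigma=2(y-4x),\qquad y-9\sigma=8(9x-y),\qquad -4x\le\sigma\le x .$$
By Propositions 5 and 6, it suffices to find parameters that satisfy the hypotheses of Proposition 7 and
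$$\|(y,\sigma)-\Psi(N,s,u,t)\|\le Rt. \tag{7}$$
For part (2) we must use variant II.

Let $g(t)$ be the value of $\Psi_2(1,s,u_0,t)$ in variant II. It does not depend on $s$:
$$g(t)=-324H^2t^2+w_2t+\alpha+36\sigma(W)-1092u_0^2H^2 .$$
For $t\ge u_0$ we have $0<g(t)-g(t+1)\le973H^2t$.

### Case 1: $\sigma\le g(u_0)$

We prove both parts at once, using variant II with $N=1$ and $u=u_0$. Condition (6) is then automatic.

Choose $t\ge u_0$ with $g(t+1)<\sigma\le g(t)$. Then $|\sigma-\Psi_2|\le Rt$ and $\sigma=-324H^2t^2+O(t)$. Since $\sigma\ge-4x$, it follows that $t=O(\sqrt x)$.

By (4),
$$\Psi_1=\beta s+324H^2t^2+O(t),\qquad 0<\beta\le(48\kappa+672\lambda)t,$$
where $\beta$ and the error term do not depend on $s$. The real solution $s^*$ of $\Psi_1=y$ satisfies
$$\beta s^*=y+\sigma+O(t)\ge 2C\sqrt x-O(\sqrt x).$$
Since $\beta=O(\sqrt x)$, we have $s^*\ge5$ when $C$ is large. Choose $s\equiv3\pmod6$ with $s^*\le s<s^*+6$. Then $(1,s)$ is admissible and $|y-\Psi_1|\le6\beta\le Rt$. So (7) holds.

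### Case 2: $\sigma>g(u_0)$

We take $t=u$, with the following choices.

* For part (1), use variant I and $u=u_0$.
* For part (2), we may assume $\varepsilon<\frac14$. Use variant II and $u=\lceil x^\varepsilon\rceil$. Since $C_\varepsilon x^{1/2+\varepsilon}\le9x-y\le5x$, a large $C_\varepsilon$ forces $x$ to be as large as we wish. In particular $u\ge u_0$.

In both situations $u^2=O(\sqrt x)$.

*Choice of $s$.* By (4), the variable $N$ cancels in
$$\Psi_1-9\Psi_2=\beta's+O(u^2),\qquad \beta'=48\kappa+(672+768\theta)\lambda u,$$
and the error term depends on neither $N$ nor $s$. Choose $s\equiv3\pmod6$ with
$$|\Psi_1-9\Psi_2-(y-9\sigma)|\le6\beta'. \tag{8}$$
Then $\beta's=8(9x-y)+O(\sqrt x)$. For large $C$ this gives
$$us\asymp 9x-y. \tag{9}$$
In particular $s>0$ and $us=O(x)$.

*Choice of $N$.* The function $-1416H^2u^2+w_2u$ is decreasing for $u\ge u_0$. So (4) gives
$$\Psi_2(1,s,u,u)\le g(u_0)<\sigma .$$
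Increasing $N$ by one increases $\Psi_2$ by $\alpha$. Hence there is an integer $N\ge1$ with
$$|\Psi_2-\sigma|\le\alpha. \tag{10}$$
It satisfies $\alpha N\le\sigma+O(us+u^2)$, so $N=O(x)$. By (8) and (10),
$$|\Psi_1-y|\le6\beta'+9\alpha\le Ru .$$
Thus (7) holds.

*Admissibility.* By (9), $s\gg C\sqrt x$ in part (1), and $s\gg C_\varepsilon\sqrt x$ in part (2). Since $N=O(x)$, we have $s\ge5\sqrt N$ once these constants are large.

*Condition (6) in part (2).* Lemma 1 with $\eta=\varepsilon/2$, together with $s=O(x)$, gives a solution of (1) with $\gcd(h_i,N)=O_\varepsilon(x^{\varepsilon/2})$. Since $u\ge x^\varepsilon$, condition (6) holds for large $x$, and hence for large $C_\varepsilon$.

This proves Theorem A. ∎

Siegel's theorem is needed only for condition (6) in Case 2. It makes $C_\varepsilon$ ineffective.

## 7. Proof of Theorem B

We use two published results.

* **Catanese's isotropic subspace theorem** [Ca1, Theorem 1.10]. Let $X$ be a compact Kähler manifold, and let $V\subset H^1(X,\mathbb C)$ be a subspace of dimension at least $2$ on which the cup product vanishes. Then $V\subset \varphi^*H^1(X',\mathbb C)$ for a fibration $\varphi:X\to X'$ onto a curve of genus at least $2$.
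* **Lu–Zuo** [LZ, Theorem 3.1]. Let $S$ be a minimal surface of general type and maximal Albanese dimension with $K_S^2<\frac92\chi(\mathcal O_S)$. Then its Albanese map factors through the quotient of $S$ by a nontrivial involution.

Let $S$ and $G$ be as in Theorem B. Choose two-dimensional isotropic subspaces $V_1,V_2$ in the first cohomology of the two factors of $G$. They give fibrations $\varphi_i:S\to X_i$ onto curves of genus at least $2$. The map $H^2(G,\mathbb C)\to H^2(S,\mathbb C)$ is injective, so the cup products of $V_1$ with $V_2$ span a space of dimension $4$. Hence $\varphi=(\varphi_1,\varphi_2):S\to X_1\times X_2$ does not factor through a curve, and so it is surjective.

It remains to prove the following statement. We use induction on $\deg\varphi$, following the scheme of [LZ, §4].

*If a minimal surface $S$ has a surjective morphism $\varphi$ to $X_1\times X_2$, then $\delta=K_S^2-4\chi$ is positive and $\chi\le2\delta^2$.*

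Such a surface is of general type and of maximal Albanese dimension, and $\chi\ge1$. If $K_S^2\ge\frac92\chi$, then $\delta$ is a positive integer and $\chi\le2\delta\le2\delta^2$.

Otherwise let $\iota$ be the involution given by Lu and Zuo. Since $X_1\times X_2$ embeds in an abelian variety, $\varphi\circ\iota=\varphi$. The minimal model $S'$ of $S/\iota$ then has a morphism onto $X_1\times X_2$ of degree $\frac12\deg\varphi$. By induction, its invariants satisfy $\delta'>0$ and $\chi'\le2\delta'^2$.

The surface $S$ is birational to a double cover of $S'$ with reduced, possibly empty, branch divisor in a class $2L$. The canonical resolution [BHPV, V.22] gives integers $m_i\ge1$ with
$$K_S^2\ge2(K_{S'}+L)^2-2\sum(m_i-1)^2,\qquad
\chi=2\chi'+\tfrac12L\cdot(K_{S'}+L)-\tfrac12\sum m_i(m_i-1).$$
Put $k=K_{S'}\cdot L$, a nonnegative integer. These formulas give
$$\delta\ \ge\ 2\delta'+2k+2\sum(m_i-1)\ \ge\ 2\delta'+2k\ >\ 0 .$$
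By the Hodge index theorem, $L^2\le k^2/K_{S'}^2\le k^2$. Therefore
$$\chi\le2\chi'+\tfrac12(k+k^2)\le4\delta'^2+k^2\le\delta^2 .$$
This completes the induction. ∎
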